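\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{clm}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\BB}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Sharp regularity of $\cC^{1,\beta}$ solutions]{Sharp $W^{2,p}$ and partial $\cC^{2,\alpha}$ regularity for $\cC^{1,\beta}$ solutions of the complex Monge-Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u\in\cC^{1,\beta}$ be a plurisubharmonic solution of $\det(u_{i\bar j})=f$ on a domain in $\C^n$, where $0<f\in\cC^\alpha$ and $\beta\in(0,1)$ is arbitrary. We show that $u$ is $\cC^{2,\alpha}$ outside a closed set of zero $(2n-1-\beta)$-dimensional Hausdorff measure, and that $u\in W^{2,p}_{\rm loc}$ for $p=(1+\beta)/(1-\beta)$. Both exponents are optimal, even for $f\equiv1$, in the whole range $\beta\le1-2/n$ in which singularities can occur.
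\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\C^n$, $n\ge2$, be a domain. We study plurisubharmonic solutions of
\begin{equation}\label{CMA}
\det(u_{i\bar j})=f
\end{equation}
with $f$ positive and H\"older continuous. Smooth solutions for smooth global data were constructed by Yau (\cite{Y}) and by Caffarelli, Kohn, Nirenberg and Spruck (\cite{CKNS}), and weak solutions by Bedford and Taylor (\cite{BT}). A local weak solution can be singular however regular $f$ is. B\l ocki's example (\cite{Bl})
\begin{equation}\label{blocki}
(1+|z_n|^2)|z'|^{2-2/n},\qquad z'=(z_1,\dots,z_{n-1}),
\end{equation}
has a smooth positive right hand side, and Wang and Wang (\cite{WW}) found solutions which are not even in $W^{2,1}_{\rm loc}$. Interior estimates therefore require some assumption on $u$.

Dinew, Zhang and Zhang (\cite{DZZ}) obtained the $\cC^{2,\alpha}$ estimate for $u\in\cC^{1,1}$, and Y.~Wang (\cite{Wa}) obtained it when $\Delta u$ is bounded. Li, Li and Zhang (\cite{LLZ}) showed that $u\in\cC^{1,\beta}$ suffices if
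\[
\beta>\beta_0=1-\frac{\alpha}{n(2+\alpha)-1}.
\]
Building on their theorem, Deng, Hu, Huang, Liu, Sheng and Zhang (\cite{DHH}) recently reached the exponent of (\ref{blocki}).

\begin{theorem}[\cite{LLZ} for $\beta>\beta_0$, \cite{DHH} in general]\label{thm1}
Let $0<\alpha<1$ and $1-2/n<\beta<1$. Let $u\in PSH(\Omega)\cap\cC^{1,\beta}(\Omega)$ be a weak solution of (\ref{CMA}) with $0<\lambda\le f\in\cC^\alpha(\Omega)$. Then for $\Omega'\Subset\Omega$ the norm $\|u\|_{\cC^{2,\alpha}(\Omega')}$ is bounded in terms of $n,\alpha,\beta,\lambda$, $\|u\|_{\cC^{1,\beta}(\Omega)}$, $\|f\|_{\cC^\alpha(\Omega)}$ and $\dist(\Omega',\partial\Omega)$.
\end{theorem}

Jin, Liu and Zhang (\cite{JLZ}) extended this to the little H\"older class at $\beta=1-2/n$ and to Hessian equations. These results do not apply to general $\cC^{1,\beta}$ solutions with $\beta\le1-2/n$. Our purpose is to determine how much regularity remains in that range. Define the \emph{singular set} $\Sigma$ of $u$ as the complement in $\Omega$ of the largest open set on which $u$ is locally $\cC^{2,\alpha}$. We use the convention $\dist(z,\emptyset)=\infty$.

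\begin{theorem}\label{thm2}
Let $\alpha,\beta\in(0,1)$ be arbitrary, and put
\[
p=\frac{1+\beta}{1-\beta}.
\]
Let $u\in PSH(\Omega)\cap\cC^{1,\beta}(\Omega)$ be a weak solution of (\ref{CMA}) with $0<\lambda\le f\in\cC^\alpha(\Omega)$. Then $u\in W^{2,p}_{\rm loc}(\Omega)$ and $\mathcal H^{2n-1-\beta}(\Sigma)=0$. More precisely, for every $\Omega'\Subset\Omega$,
\begin{equation}\label{mainest}
\int_{\Omega'}\Big(|\nabla^2u|^{p}+\dist(z,\Sigma)^{-1-\beta}\Big)\,dV\le C,
\end{equation}
where $C$ depends only on $n,\alpha,\beta,\lambda$, $\|u\|_{\cC^{1,\beta}(\Omega)}$, $\|f\|_{\cC^\alpha(\Omega)}$, $\Omega'$ and $\Omega$.
\end{theorem}

Neither exponent can be improved for any $\beta$ left open by Theorem \ref{thm1}.

\begin{theorem}\label{thm3}
Let $n\ge3$, $0<\beta\le1-2/n$ and $\eps>0$. There is a plurisubharmonic weak solution $u\in\cC^{1,\beta}$ of $\det(u_{i\bar j})=1$ on a ball in $\C^n$ such that
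\[
u\notin W^{2,p+\eps}_{\rm loc}\qquad\text{and}\qquad\dim_{\mathcal H}\Sigma>2n-1-\beta-\eps.
\]
\end{theorem}

Thus the best Sobolev exponent and the best bound on the dimension of $\Sigma$ are determined for every $\beta\in(0,1)$. At $\beta=1-2/n$ they are $n-1$ and $2n-2+2/n$, and for larger $\beta$ the singular set is empty. In particular (\ref{blocki}), which is singular along one complex line and lies in $W^{2,q}_{\rm loc}$ for $q<n(n-1)$, is far from the worst solution in its H\"older class.

The closest results of this kind that we know of concern the real equation. Mooney (\cite{M1,M2}) proved that convex solutions in $\mathbb R^n$ are in $W^{2,1}_{\rm loc}$ and are strictly convex outside an $\mathcal H^{n-1}$-null set, and he showed by Cantor type examples that this is optimal. His proofs use the sections of a convex function, which are not at our disposal.

Here is the plan of the proof. Let $w$ be the maximal plurisubharmonic function on a ball with the boundary values of $u$. We show that $\Sigma\subset\{w=u\}$, and a Hardy inequality shows that $1/(w-u)$ is locally integrable. This controls $\Sigma$. The inclusion is a form of the Pogorelov estimate of Hung, Liu and Trudinger (\cite{HLT}). Their theorem concerns classical solutions with zero boundary values, so we prove the version that we need.

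Our main tool is a family of functions $\Theta_\tau\le\tau$, which play the role of $\frac12\log\Delta u$ measured at a finite scale. They are subsolutions of the linearized equation although $f$ is only H\"older continuous. Each of them bounds one piece of $\int(\Delta u)^p$ by a capacity. The barriers $1+\tau-\Theta_\tau$ show that these capacities are almost additive, and this is what gives the endpoint exponent $p$.

Several ingredients come from earlier work. Touching $u$ from below by its mollifications is the method of \cite{DHH}, who also conclude by appealing to \cite{LLZ}. Mollification with a variable radius goes back to Kiselman (\cite{Ki}) and Demailly (\cite{De}), and a scale depending on $u$ is used for localization in \cite{HLT}. The profile $r^2-r^{2+a}$ used below is in the spirit of Ishii and Lions (\cite{IL}) and of \cite{HLT}. The examples follow Mooney's idea of placing Pogorelov type singularities over a Cantor set. Ours is self-affine, and its dimension is given by a theorem of Falconer (\cite{Fa}).

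\section{Preliminaries}

We write $B_r=B_r(0)$ and $\Delta u=\sum u_{i\bar i}$, and $\tr_gH=\tr(g^{-1}H)$ for Hermitian matrices $g>0$ and $H$. We normalize $dd^c$ so that $(dd^c|z|^2)^n$ is Lebesgue measure $dV$. A weak solution is a continuous plurisubharmonic function with $(dd^cu)^n=f\,dV$. The comparison principle and the Chern-Levine-Nirenberg inequality will be used freely. Throughout,
\[
\gamma=1+\beta,\qquad p=\frac{\gamma}{2-\gamma}.
\]

\begin{proposition}[\cite{BT}; see Theorems 5.7 and 6.7 there]\label{BT}
Let $f_0\ge0$ be a constant.

(1) If $u$ is continuous and plurisubharmonic and $(dd^cu)^n\ge f_0\,dV$, then the mollifications of $u$ satisfy the same inequality.

(2) For a ball $B$ and $\varphi\in\cC(\bar B)$ there is a unique $v\in PSH(B)\cap\cC(\bar B)$ with $(dd^cv)^n=f_0\,dV$ and $v=\varphi$ on $\partial B$. If $\varphi\in\cC^2(\bar B)$, then on each ball $B'\Subset B$
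\[
\|v\|_{\cC^{1,1}(B')}\le C(n,B,B')\big(\|\varphi\|_{\cC^2(\bar B)}+f_0^{1/n}\big).
\]
\end{proposition}

Suppose in (2) that $\varphi$ is only $\cC^{1,\beta}$ near $\bar B$. Its mollification at scale $\delta$ differs from it by $O(\delta^\gamma)$ and has $\cC^2$ norm $O(\delta^{\gamma-2})$. By comparison, $v$ is within $O(\delta^\gamma)$ of a function whose $\cC^{1,1}(B')$ norm is $O(\delta^{\gamma-2})$. Taking $\delta=|y|$ gives
\begin{equation}\label{second}
|v(z+y)+v(z-y)-2v(z)|\le C|y|^\gamma\qquad(z\pm y\in B').
\end{equation}
Hence $v\in\cC^{1,\beta}_{\rm loc}(B)$, a fact proved in \cite{LLZ2}.

\medskip

Let $\rho$ and $\tilde\rho$ be the probability densities on $\C^n$ proportional to $(1-|\xi|^2)_+^3$ and $(1-|\xi|^2)_+^4$. For a continuous plurisubharmonic function $u$ we set
\[
\Phi(z,t)=\int u(z+e^t\xi)\rho(\xi)\,dV(\xi),\qquad V(z,t)=\Phi(z,t)-u(z),
\]
\[
m(z,t)=\int\Delta u(z+e^t\xi)\rho(\xi)\,dV(\xi),\qquad
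\tilde m(z,t)=\int\Delta u(z+e^t\xi)\tilde\rho(\xi)\,dV(\xi).
\]
The last two expressions are understood as integrals against the measure $\Delta u$. Since $\rho\in\cC^2$, the function $\Phi$ is $\cC^2$ in $(z,t)$. The field $\xi\rho$ is a negative multiple of $\nabla\tilde\rho$, and $-2n\tilde\rho-\xi\cdot\nabla\tilde\rho=(2n+8)(\rho-\tilde\rho)$. Therefore
\begin{equation}\label{Phit}
\Phi_t=\kappa_ne^{2t}\tilde m,\qquad \tilde m_t=(2n+8)(m-\tilde m),
\end{equation}
with a constant $\kappa_n>0$. For a solution with $f\ge\lambda$ we have $\tilde m\ge n\lambda^{1/n}$, so $\Phi_t>0$.

\begin{proposition}\label{morrey}
Let $0<\beta'<1$. If $V(z,t)\le K'e^{(1+\beta')t}$ for all $z$ in a ball $B$ and all $t\le t_1$, then on each ball $B'\Subset B$ the $\cC^{1,\beta'}$ norm of $u$ is bounded in terms of $n,\beta',K',t_1,B,B'$ and $\sup_B|u|$.
\end{proposition}

Indeed, integrating (\ref{Phit}) over $[t-\log2,t]$ shows that the measure $\Delta u$ gives mass $O(\delta^{2n-1+\beta'})$ to small balls $B_\delta(z)$. The assertion is then the classical estimate for Newtonian potentials of such measures; see for instance the appendix of \cite{DHH}.

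We shall let $t$ depend on $z$. Given $(z_0,t_0)$ and a complex linear form $b$ on $\C^n$, let $H_b$ be the complex Hessian at $z_0$ of
\[
z\longmapsto\Phi\big(z,\,t_0+e^{-t_0}\re b(z-z_0)\big).
\]
If $t(z)$ is a real $\cC^2$ function with $t(z_0)=t_0$, and $b=2e^{t_0}\partial t(z_0)$, the chain rule gives
\begin{equation}\label{chain}
\big(\partial_i\partial_{\bar j}[\Phi(z,t(z))]\big)=H_b+\Phi_t\cdot(t_{i\bar j})\qquad\text{at }z_0.
\end{equation}
The next proposition expresses the strict concavity of the determinant. It is proved in the appendix.

\begin{proposition}\label{stab}
There are $\eps_n\in(0,1)$ and $C_n$, depending only on $n$, with the following property. Let $g>0$ be a Hermitian matrix and $0<\eps\le\eps_n$. Let $u$ be continuous and plurisubharmonic near $\bar B_{e^{t_0}}(z_0)$, with $(dd^cu)^n\ge(1-\eps^2)^n\det g\,dV$ there. Then $H_b>0$ for every $b$. If $\tr_gH_b\le n+\eps^2$ for some $b$, then
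\[
|m-\tr g|+|\tilde m-\tr g|\le C_n\eps\tr g\qquad\text{at }(z_0,t_0).
\]
\end{proposition}

Finally we need some linear potential theory. Let $D$ be a bounded open set, and let $T$ be a continuous, strictly positive $(n-1,n-1)$-form near $\bar D$ which is closed as a current. Then
\[
\E(\phi,\psi)=\int_Dd\phi\wedge d^c\psi\wedge T
\]
is an inner product on $H^1_0(D)$ equivalent to the usual one. For a measurable set $E\Subset D$ put
\[
\capa(E)=\inf\{\E(\psi,\psi):\ \psi\in H_0^1(D),\ \psi\ge1\text{ a.e. on }E\}.
\]

\begin{proposition}\label{cap}
Let $Q>0$ be locally Lipschitz near $\bar D$, and let $\mu\ge0$ be a measurable function with $\E(Q,\psi)\ge\int\psi\mu\,dV$ for all $0\le\psi\in\cC_c^\infty(D)$. Let $E,F\Subset D$ be measurable, let $q>0$, and suppose that $Q\le q$ on $E$ and $Q\ge q+1$ on $F$. Then
\begin{gather}
\int_E\mu\,dV\le q\capa(E),\label{cap1}\\
\capa(E)\le(q+1)^2\big(\capa(E\cup F)-\capa(F)\big).\label{cap2}
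\end{gather}
\end{proposition}

\begin{proof}
By density and Fatou's lemma the hypothesis holds for all $0\le\psi\in H^1_0(D)$. For $\psi\in\cC^\infty_c(D)$ the Cauchy-Schwarz inequality gives the usual Hardy inequality
\[
\int\psi^2\mu\,Q^{-1}dV\le\E(Q,\psi^2/Q)\le\E(\psi,\psi).
\]
The inequality between the outer terms extends to $H_0^1(D)$ and implies (\ref{cap1}).

Let $e_F$ be the minimizer defining $\capa(F)$. By truncation, $0\le e_F\le1$ and $e_F=1$ a.e. on $F$. Moreover $\E(e_F,\phi)=0$ whenever $\phi\in H_0^1(D)$ vanishes a.e. on $F$. This applies to $\phi=(e_F-Q/(q+1))_+$, and gives $\E(\phi,\phi)=-\E(Q,\phi)/(q+1)\le0$. Hence $e_F\le q/(q+1)$ a.e. on $E$. The function $\psi=e_{E\cup F}-e_F$ is thus at least $1/(q+1)$ a.e. on $E$. It vanishes a.e. on $F$, so it is orthogonal to $e_F$, and
\[
\capa(E\cup F)-\capa(F)=\E(\psi,\psi)\ge(q+1)^{-2}\capa(E).\qedhere
\]
\end{proof}

\section{The main estimate and the key lemma}

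By covering $\Omega'$ with small balls and replacing $u$ by $r^{-2}u(z_0+rz)$, we may assume that $u$ is a weak solution in $B_3$ and that
\begin{equation}\label{data}
f\ge\lambda,\qquad\|u\|_{\cC^{1,\beta}(B_3)}+\|f\|_{\cC^\alpha(B_3)}\le K.
\end{equation}
In this section and the next, $C$ and $c$ denote positive constants depending only on $n,\alpha,\beta,\lambda,K$, which we call the data. For $z\in\bar B_1$ and $t\le0$ we have
\begin{equation}\label{Vbound}
0\le V(z,t)\le Ke^{\gamma t},\qquad0<\Phi_t(z,t)\le K.
\end{equation}
Introduce the maximal function
\[
\M(z)=\sup_{t\le0}e^{-2t}V(z,t).
\]

\begin{theorem}[Main estimate]\label{mthm}
Under the assumptions (\ref{data}),
\[
\int_{B_{1/2}}\M^p\,dV+\int_{B_{1/4}}\dist(z,\Sigma)^{-\gamma}\,dV\le C.
\]
\end{theorem}

This implies Theorem \ref{thm2}. By (\ref{Phit}), $e^{-2t}V(\cdot,t)\to\frac12\kappa_n\Delta u$ in distributions as $t\to-\infty$. Since $p>1$, we get $\|\Delta u\|_{L^p(B_{1/2})}\le C$, and the Calder\'on-Zygmund estimate yields (\ref{mainest}). The integrability of $\dist(\cdot,\Sigma)^{-\gamma}$ shows that the $\delta$-neighbourhood of a compact subset of $\Sigma$ has volume $o(\delta^\gamma)$. Such a subset is therefore covered by $o(\delta^{\gamma-2n})$ balls of radius $2\delta$, and $\mathcal H^{2n-\gamma}(\Sigma)=0$.

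We shall deduce Theorem \ref{mthm} from the following lemma.

\begin{lemma}[Key Lemma]\label{klm}
Assume (\ref{data}).

(1) Let $w\in PSH(B_1)\cap\cC(\bar B_1)$ with $w\le u$ on $\partial B_1$. For every $\sigma>0$ there are $\varrho_\sigma,C_\sigma>0$ such that
\begin{equation}\label{Csigma}
\|u\|_{\cC^{2,\alpha}(B_{\varrho_\sigma}(z))}\le C_\sigma\qquad\text{whenever }w(z)-u(z)\ge\sigma.
\end{equation}
They depend only on $\sigma$, the data and the modulus of continuity of $w$.

(2) Let $D\Subset B_1\setminus\Sigma$ be open, and let $\capa$ be the capacity in $D$ defined by $T=(dd^cu)^{n-1}$. Then for every measurable $E\Subset D$
\[
\int_E\M^p\,dV\le C\big(1+\capa(E)\big).
\]
The constant does not depend on $D$ or $E$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{mthm}]
Let $w$ solve $(dd^cw)^n=0$ in $B_1$ with $w=u$ on $\partial B_1$, and put $\eta=w-u\ge0$. Then $|w|\le K$, and $\eta\in\cC^1(B_1)$ by (\ref{second}). By Lemma \ref{klm}(1), $\eta=0$ on $\Sigma\cap B_1$. The closed positive current
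\[
S=\sum_{k=0}^{n-1}(dd^cu)^k\wedge(dd^cw)^{n-1-k}
\]
satisfies $S\ge(dd^cu)^{n-1}$ and $dd^c\eta\wedge S=-f\,dV$. Its mass in $B_{3/4}$ is at most $C$, by the Chern-Levine-Nirenberg inequality.

Fix $\chi\in\cC_c^\infty(B_{3/4})$ with $\chi=1$ on $B_{1/2}$. For $\eps>0$ we integrate by parts, which is justified by mollifying $\eta$:
\begin{align*}
\int\frac{\chi^2f}{\eta+\eps}\,dV&=\int d\Big(\frac{\chi^2}{\eta+\eps}\Big)\wedge d^c\eta\wedge S\\
&\le2\int d\chi\wedge d^c\chi\wedge S-\frac12\int\frac{\chi^2}{(\eta+\eps)^2}\,d\eta\wedge d^c\eta\wedge S.
\end{align*}
Letting $\eps\to0$, we obtain
\begin{equation}\label{hardy}
\int_{B_{1/2}}\frac{dV}{\eta}+\int_{\{\eta>0\}}\frac{\chi^2}{\eta^2}\,d\eta\wedge d^c\eta\wedge S\le C.
\end{equation}
In particular $\eta>0$ a.e. in $B_{1/2}$.

Let $z\in B_{1/4}$ with $\dist(z,\Sigma)<1/8$, and let $z_0\in\Sigma$ be a nearest point. Since $\eta\ge0$ and $\eta(z_0)=0$, (\ref{second}) gives
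\[
\eta(z)\le\eta(z)+\eta(2z_0-z)-2\eta(z_0)\le C\dist(z,\Sigma)^\gamma.
\]
Together with (\ref{hardy}), this bounds the second integral in the theorem.

For $h>0$ take $E=B_{1/2}\cap\{\eta>h\}$ and $D=B_{3/4}\cap\{\eta>h/4\}\Subset B_1\setminus\Sigma$. The Lipschitz function $\psi=\chi\min\{1,(2\eta/h-1)_+\}$ has compact support in $D$ and equals $1$ on $E$. By (\ref{hardy}),
\[
\capa(E)\le2\int d\chi\wedge d^c\chi\wedge S+8\int_{\{\eta>0\}}\frac{\chi^2}{\eta^2}\,d\eta\wedge d^c\eta\wedge S\le C.
\]
Lemma \ref{klm}(2) now gives $\int_E\M^p\,dV\le C$, and we let $h\to0$.
\end{proof}

We next define the auxiliary functions used to prove the key lemma. Set
\[
a=\alpha/2,\qquad r_0=3^{-1/a},\qquad\omega(r)=r^2-r^{2+a}.
\]
For $0<r\le r_0$ one has
\begin{equation}\label{omega}
\tfrac23r^2\le\omega\le r^2,\qquad r^2\le r\omega'\le2r^2,\qquad\frac{r(r\omega')'}{r\omega'}\le2-ar^a.
\end{equation}
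For $z\in\bar B_1$ and $s\ge0$ let
\begin{equation}\label{W}
W(z,s)=\max_{0\le r\le r_0}\big\{V(z,\log r-s)-\omega(r)\big\},
\end{equation}
where the expression in braces is $0$ at $r=0$. The function $W$ is continuous and nonnegative. In the variable $s$ it is Lipschitz and nonincreasing, and it is strictly decreasing as long as it is positive.

When $W(z,s)>0$, let $r(z,s)>0$ be the smallest maximizer in (\ref{W}), which is a Borel function of $(z,s)$. For $r=r(z,s)$, (\ref{Vbound}) gives $\frac23r^2\le Ke^{-\gamma s}r^\gamma$. Hence
\begin{equation}\label{Wbound}
r(z,s)\le Ce^{-ps},\qquad W(z,s)\le h_s:=C_1e^{-2ps},
\end{equation}
with $C_1$ depending only on the data. Let $s_0>0$ be a large constant, depending only on the data, to be fixed in Section 4. For $s\ge s_0$ we have $r(z,s)<r_0$, so the first order condition at $r=r(z,s)$ reads
\begin{equation}\label{ell}
\Phi_t(z,\log r-s)=r\omega'(r)=:\ell(z,s).
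\end{equation}
Consequently $\partial_sW=-\ell$ wherever $s>s_0$, $W>0$ and this derivative exists.

Our auxiliary functions are
\[
\Theta_\tau(z)=\min\{s\ge s_0:\ W(z,s)\le h_\tau\},\qquad\tau\ge s_0.
\]
They are continuous on $\bar B_1$, by the strict monotonicity of $W$. By (\ref{Wbound}),
\begin{equation}\label{Thetatau}
s_0\le\Theta_\tau\le\tau.
\end{equation}
If $\Theta_\tau(z)>s_0$, then $W(z,\Theta_\tau(z))=h_\tau$. As $\tau\to\infty$, $\Theta_\tau(z)$ increases to the least $s\ge s_0$ with $W(z,s)=0$. We denote this value by $\Theta_\infty(z)$; it is $\infty$ if there is no such $s$. We have
\begin{equation}\label{MTheta}
c\,\M\le e^{2\Theta_\infty}\le C(1+\M).
\end{equation}
Indeed, $W(z,s)=0$ once $e^{2s}\ge\frac32\M(z)$. Conversely, if $W(z,s)=0$, then $e^{-2t}V(z,t)\le e^{2s}$ for $t\le\log r_0-s$, while $e^{-2t}V(z,t)\le Kr_0^{-2}e^{2s}$ for the remaining $t\le0$.

On $B_1\setminus\Sigma$ we also set, with a constant $N=N(n)$ to be fixed in Section 4,
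\[
\mu_\tau(z)=
\begin{cases}
1/\ell(z,\Theta_\tau(z)),&\text{if }\Theta_\tau(z)>s_0\text{ and }|\Theta_\tau(z)-\frac12\log\Delta u(z)|>N,\\
0,&\text{otherwise.}
\end{cases}
\]

\begin{clm}\label{clm}
For suitable $s_0$ and $N$, the following hold for all $\tau\ge s_0$.

(1) Let $w\in PSH(B_1)\cap\cC(\bar B_1)$, $\eta=w-u$ and $A\ge0$. For every nonempty open set $U\subset B_1$,
\[
\max_{\bar U}(\Theta_\tau+A\eta)\le\max\Big\{\max_{\partial U}(\Theta_\tau+A\eta),\ C\log(2+A)+A\max_{\bar U}\eta\Big\}.
\]

(2) The function $\Theta_\tau$ is locally semiconvex in $B_1\setminus\Sigma$, and there
\[
dd^c\Theta_\tau\wedge(dd^cu)^{n-1}\ge c\,\mu_\tau\,dV
\]
in the sense of measures.
\end{clm}

\begin{proof}[Proof of the key lemma]
(1) Put $\eta=w-u$. Choose $\vartheta\in(0,1/2)$ so small that the number $\beta'$ defined by $1+\beta'=2p/(p+3\vartheta)$ exceeds $\beta_0$. The assertion is vacuous for $\sigma>2K$. So it suffices to show that if it holds for $\sigma$, then it holds for $(1-\vartheta)\sigma$. Below, $C'$ and $\tau'$ may also depend on $\sigma,\varrho_\sigma,C_\sigma$.

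On $\{\eta\ge\sigma\}$ we have $\Theta_\tau\le\Theta_\infty\le C'$, by (\ref{Csigma}) and (\ref{MTheta}). If $U=\{0<\eta<\sigma\}$ is not empty, apply Claim \ref{clm}(1) to it with $A=\tau/\sigma$. On $\partial U$ either $\eta=0$, where we use (\ref{Thetatau}), or $\eta=\sigma$. This gives
\[
\Theta_\tau\le(1-\eta/\sigma)\tau+C'\log(2+\tau)\qquad\text{in }U.
\]
Hence $\Theta_\tau\le3\vartheta\tau$ on $G=\{\eta>(1-2\vartheta)\sigma\}$ for all $\tau\ge\tau'$. For $z\in G$ and large $\tau$ we may take $s=3\vartheta\tau$ and $r=e^{-p\tau}$ in (\ref{W}), and obtain
\[
V\big(z,-(p+3\vartheta)\tau\big)\le(C_1+1)e^{-2p\tau}.
\]
That is, $V(z,t)\le C'e^{(1+\beta')t}$ for $z\in G$ and $t\le0$. The set $G$ contains a ball of controlled radius about each point of $\{\eta\ge(1-\vartheta)\sigma\}$. On such a ball we apply Proposition \ref{morrey}, and then the case $\beta'>\beta_0$ of Theorem \ref{thm1}. This proves (\ref{Csigma}) for $(1-\vartheta)\sigma$.

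\smallskip
(2) Put $L=2N+1$ and $Q_\tau=1+\tau-\Theta_\tau\ge1$. For integers $j\ge1$ let
\[
E_{\tau,j}=\{z\in E:\ j\le Q_\tau(z)<j+1,\ \ \Theta_\infty(z)\le\Theta_\tau(z)+L\}.
\]

\emph{Step 1: a pointwise inequality.} Let $z\in E$. Then $\Theta_\infty(z)<\infty$, because $z\notin\Sigma$. Suppose that $\Theta_\infty(z)\ge s_0+L$. The map $s\mapsto W(z,s)$ is a decreasing Lipschitz bijection of $(s_0,\Theta_\infty(z))$ onto $(0,W(z,s_0))\subset(0,h_{s_0})$. Its derivative is $-\ell$ a.e., and its inverse sends $h_\tau$ to $\Theta_\tau(z)$. Changing variables from $\tau$ to $h_\tau$ and then to $s$, we find at $z$
\[
\int_{s_0}^\infty\mu_\tau\,\mathbf 1_{\{\Theta_\infty\le\Theta_\tau+L\}}\,2p\,h_\tau\,d\tau
=\Big|\Big\{s\in[\Theta_\infty-L,\Theta_\infty]:\ |s-\tfrac12\log\Delta u|>N\Big\}\Big|\ge1.
\]
Where $\Theta_\infty\le\Theta_\tau+L$ we have $e^{2p\Theta_\infty}h_\tau\le Ce^{-2pQ_\tau}$. Multiplying by $e^{2p\Theta_\infty}$ and using (\ref{MTheta}), we get at every point of $E$
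\begin{equation}\label{pointwise}
\M^p\le C+C\sum_{j\ge1}e^{-2pj}\int_{s_0}^\infty\mu_\tau\,\mathbf 1_{E_{\tau,j}}\,d\tau.
\end{equation}

\emph{Step 2: a single value of $\tau$.} Since $T$ is closed, Claim \ref{clm}(2) gives
\[
\E(Q_\tau,\psi)=\int\psi\,dd^c\Theta_\tau\wedge T\ge c\int\psi\mu_\tau\,dV\qquad(0\le\psi\in\cC_c^\infty(D)).
\]
So Proposition \ref{cap} applies to $Q_\tau$, and (\ref{cap1}) yields
\begin{equation}\label{onetau}
\int_{E_{\tau,j}}\mu_\tau\,dV\le C(j+1)\capa(E_{\tau,j}).
\end{equation}

\emph{Step 3: summation in $\tau$.} Fix $j$ and $\tau_0\in[s_0,s_0+L+2)$. Put
\[
\tau_k=\tau_0+k(L+2),\qquad F_k=\bigcup_{0\le i<k}E_{\tau_i,j}.
\]
If $z\in E_{\tau_i,j}$ with $i<k$, then $\Theta_{\tau_k}(z)\le\Theta_\infty(z)\le\Theta_{\tau_i}(z)+L$, so that
\[
Q_{\tau_k}(z)\ge Q_{\tau_i}(z)+\tau_k-\tau_i-L\ge j+2.
\]
Thus $Q_{\tau_k}\ge j+2$ on $F_k$, while $Q_{\tau_k}\le j+1$ on $E_{\tau_k,j}$. By (\ref{cap2}),
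\[
\sum_{k\ge0}\capa(E_{\tau_k,j})\le(j+2)^2\sum_{k\ge0}\big(\capa(F_{k+1})-\capa(F_k)\big)\le(j+2)^2\capa(E).
\]
We combine this with (\ref{onetau}) and then integrate in $\tau_0$, to get
\[
\int_{s_0}^\infty\int_{E_{\tau,j}}\mu_\tau\,dV\,d\tau\le C(j+2)^3\capa(E).
\]
Since $\sum_je^{-2pj}(j+2)^3<\infty$, integrating (\ref{pointwise}) over $E$ finishes the proof.
\end{proof}

Theorem \ref{thm2} is now reduced to Claim \ref{clm}.

\section{Properties of the auxiliary functions}

The term $r^{2+a}$ in $\omega$ forces two different averages of $\Delta u$ to disagree at a maximizer of (\ref{W}). By Proposition \ref{stab}, this produces a gain which outweighs the oscillation of $f$.

\begin{lemma}\label{gain}
There are constants $\eps_0=\eps_0(n,\alpha)>0$, $N=N(n)$, and $s_0$ depending only on the data, with the following property. Let $z_0\in\bar B_1$, $s\ge s_0$ and $W(z_0,s)>0$. Put $r=r(z_0,s)$ and $t_0=\log r-s$. If $g>0$ and $\det g\le f(z_0)$, then for every $b$ the matrix $H_b$ at $(z_0,t_0)$ satisfies
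\begin{align}
\tr_gH_b&\ge n+\eps_0^2r^\alpha,\label{gain1}\\
\tr_gH_b&\ge n+\eps_0^2\qquad\text{if }|s-\tfrac12\log\tr g|>N.\label{gain2}
\end{align}
\end{lemma}

\begin{proof}
Choose $\eps_0\le\eps_n$ with $2C_n\eps_0<a/(2n+8)$. Then choose $s_0$ so large that (\ref{Wbound}) forces $r<r_0$ and that $K\lambda^{-1}(2e^{-s_0})^\alpha\le\eps_0^2$.

By (\ref{Phit}), (\ref{omega}) and (\ref{ell}), we have at $(z_0,t_0)$
\begin{equation}\label{first}
e^{2s}\le\kappa_n\tilde m\le2e^{2s}.
\end{equation}
The second order condition at the maximizer is $\Phi_{tt}\le r(r\omega')'$. Hence $\Phi_{tt}/\Phi_t\le2-ar^a$. By (\ref{Phit}), $\Phi_{tt}/\Phi_t=2+(2n+8)(m/\tilde m-1)$, and so
\begin{equation}\label{secondorder}
\frac m{\tilde m}\le1-\frac{ar^a}{2n+8}.
\end{equation}

On $B_{2e^{t_0}}(z_0)$ we have $f\ge(1-\eps_0^2r^\alpha)f(z_0)$, by the choice of $s_0$. So Proposition \ref{stab} applies for every $\eps\in[\eps_0r^a,\eps_0]$. If $\tr_gH_b\le n+\eps^2$, it gives
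\[
\tfrac12\tr g\le\tilde m\le\tfrac32\tr g,\qquad|m/\tilde m-1|\le2C_n\eps.
\]
For $\eps=\eps_0r^a$ the second inequality contradicts (\ref{secondorder}), which proves (\ref{gain1}). For $\eps=\eps_0$ the first inequality and (\ref{first}) bound $|s-\frac12\log\tr g|$ by a constant $N(n)$, which proves (\ref{gain2}).
\end{proof}

\begin{proof}[Proof of Claim \ref{clm}]
(1) Dilating and mollifying $w$ changes it by a uniformly small amount on $\bar B_1$, so we may assume that $w$ is smooth. Suppose that $\Theta_\tau+A\eta$ attains its maximum at $z_0\in U$. It suffices to show that $s=\Theta_\tau(z_0)$ is at most $C\log(2+A)$, and we may assume $s>s_0$. Let $r,t_0$ be as in Lemma \ref{gain}, and let $\ell=\ell(z_0,s)$.

Near $z_0$ we have $\Theta_\tau(z)\le s-A(\eta(z)-\eta(z_0))$. By the definitions of $\Theta_\tau$ and $W$,
\[
V\big(z,t_0+A(\eta(z)-\eta(z_0))\big)\le h_\tau+\omega(r),
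\]
with equality at $z_0$. The left side equals $\Gamma(z,u(z))$, where
\[
\Gamma(z,y)=\Phi\big(z,t_0+A(w(z)-y-\eta(z_0))\big)-y.
\]
The function $\Gamma$ is $\cC^2$, and $\Gamma_y\le-1$. The equation $\Gamma(z,v(z))=h_\tau+\omega(r)$ therefore defines a $\cC^2$ function $v$ near $z_0$, with $v\le u$ and $v(z_0)=u(z_0)$. Put $g=(v_{i\bar j}(z_0))$. By (\ref{chain}), for some $b$,
\[
(1+A\ell)\,g=H_b+A\ell\,(w_{i\bar j}(z_0))\ge H_b>0.
\]
Moreover $\det g\le f(z_0)$. Otherwise, for small $\eps,\delta>0$, the function $v+\eps(\delta^2-|z-z_0|^2)$ would be a plurisubharmonic subsolution on $B_\delta(z_0)$, at most $u$ on the boundary and larger than $u$ at $z_0$. This is excluded by the comparison principle.

Now (\ref{gain1}) and (\ref{omega}) give
\[
\eps_0^2r^\alpha\le\tr_gH_b-n\le nA\ell\le2nAr^2.
\]
Since $r\le Ce^{-ps}$ by (\ref{Wbound}), it follows that $s\le C\log(2+A)$.

\smallskip
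(2) Fix $\tau$, and let $z_0\in B_1\setminus\Sigma$. If $\Theta_\tau(z_0)=s_0$, then the constant $\phi=s_0$ touches $\Theta_\tau$ from below at $z_0$, and $\mu_\tau(z_0)=0$.

Suppose that $s=\Theta_\tau(z_0)>s_0$, and let $r,t_0,\ell$ be as above. Near $(z_0,t_0)$ the function $V$ is $\cC^2$, and $V_t>0$. So the equation
\begin{equation}\label{implicit}
\Phi(z,t(z))-u(z)=h_\tau+\omega(r)
\end{equation}
defines a $\cC^2$ function $t(z)$ with $t(z_0)=t_0$. Put $\phi(z)=\log r-t(z)$. Then $W(z,\phi(z))\ge h_\tau$, so $\phi\le\Theta_\tau$ near $z_0$, with equality at $z_0$. Let $g=(u_{i\bar j}(z_0))$. By (\ref{chain}) and (\ref{implicit}), $\ell\,(\phi_{i\bar j}(z_0))=H_b-g$ for some $b$. Hence Lemma \ref{gain} gives
\begin{equation}\label{Lphi}
\tr_g(\phi_{i\bar j}(z_0))=\frac{\tr_gH_b-n}{\ell}\ge\eps_0^2\,\mu_\tau(z_0).
\end{equation}

Since $h_\tau\le V(z_0,t_0)\le Ke^{\gamma t_0}$, the number $t_0$ lies in a compact interval depending only on $\tau$ and the data. Differentiating (\ref{implicit}) twice then shows that $|\nabla^2\phi(z_0)|$ stays bounded as $z_0$ ranges over a compact subset of $B_1\setminus\Sigma$. Thus the continuous function $\Theta_\tau$ is touched from below at every point by a $\cC^2$ function, with locally uniform bounds on the Hessian at the contact point. It is therefore locally semiconvex.

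The distributional Hessian of $\Theta_\tau$ is then a measure with nonnegative singular part. By Alexandrov's theorem, the density of its absolutely continuous part is the pointwise Hessian, which exists a.e. and dominates that of $\phi$. As $(u_{i\bar j})$ is continuous off $\Sigma$, (\ref{Lphi}) gives
\[
dd^c\Theta_\tau\wedge(dd^cu)^{n-1}\ge\frac fn\,\eps_0^2\,\mu_\tau\,dV\ge c\,\mu_\tau\,dV.\qedhere
\]
\end{proof}

\section{Optimality and further discussion}

The notation $h,\ell,\chi,\dots$ of the previous two sections is no longer in force. We use the following special case of Falconer's theorem.

\begin{proposition}[\cite{Fa}]\label{falconer}
Let $P$ be a diagonal linear map of $\mathbb R^k$ whose entries, in decreasing order, are $1/3>r_1\ge\dots\ge r_k>0$. Let $J\ge2$ be an integer, and let $s\in(0,k)$ satisfy $Jr_1\cdots r_i\,r_{i+1}^{s-i}=1$, where $i=\lfloor s\rfloor$. Then for almost every $(a_1,\dots,a_J)\in\mathbb R^{kJ}$, the nonempty compact set $X$ with $X=\bigcup_j(a_j+PX)$ has Hausdorff dimension $s$.
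\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm3}]
Put $d=n-1\ge2$, write $z=(z',z_n)$, and let $\BB$ be the unit ball of $\C^d$. The assumption on $\beta$ means that $1<p\le d$. Set
\[
\theta_1=\frac1p,\qquad\theta_2=\dots=\theta_d=\frac{1-1/p}{d-1}.
\]
Then $0<\theta_i\le\theta_1<1$ and $\sum\theta_i=1$. For small $h>0$ let $P=\operatorname{diag}(h^{(1+\theta_i)/2})$, acting on $\C^d$. We have
\begin{equation}\label{P}
|\det\nolimits_\C P|^2=h^n,\qquad\|P\|\le h^{1/2},\qquad\|P^{-1}\|=h^{-1/\gamma}\le h^{-1}.
\end{equation}

\emph{Step 1: a Cantor set.} Let $\varrho=10(h\log(1/h))^{1/2}<1/4$. A maximal $3\varrho$-separated subset $\{a_1,\dots,a_J\}$ of $\frac12\BB$ has cardinality comparable to $\varrho^{-2d}$. Hence
\begin{equation}\label{J}
Jh^n=h^{1+o(1)}\qquad(h\to0).
\end{equation}
As a map of $\mathbb R^{2d}$, $P$ has its two smallest entries equal to $h^{1/\gamma}$. So for $2d-2\le s<2d$ the equation in Proposition \ref{falconer} reads $Jh^nh^{(s-2d)/\gamma}=1$. Its solution is $s=2d-\gamma+o(1)$, which does lie in this range for small $h$. We fix $h$ so small that
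\begin{equation}\label{fixh}
s>2d-\gamma-\eps,\qquad Jh^{n-(p+\eps)/p}>1.
\end{equation}
After a small perturbation, the points $a_j\in\frac12\BB$ have mutual distances greater than $2\varrho$, and the attractor $X$ of the maps $S_j(y)=a_j+Py$ has dimension $s$. The sets $S_j(\bar\BB)$ are disjoint and contained in $\frac34\BB$. For a word $I=(j_1,\dots,j_k)$ we write $|I|=k$ and $S_I=S_{j_1}\circ\dots\circ S_{j_k}$. The empty word gives the identity.

\smallskip
\emph{Step 2: the boundary values.} Let $\widetilde{\max}$ be a smooth convex regularization of the maximum of two numbers, nondecreasing in each, and equal to the maximum when they differ by at least $h$. Put
\[
Z(y)=\widetilde{\max}\Big\{2h+4h\log(1+|P^{-1}y|^2),\ \tfrac12|y|^2\Big\}-\tfrac12|y|^2.
\]
For $x\ge100\log(1/h)$ one has $x/2\ge3+4\log(1+x/h)$. Taking $x=|y|^2/h$ and using (\ref{P}), we see that $Z=0$ for $|y|\ge\varrho$. On $P\BB$ we have $|y|^2\le h$, so the regularized maximum equals its first argument there. Also $dd^c\log(1+|y|^2)\ge\frac14dd^c|y|^2$ on $\BB$. Hence $\zeta=\sum_jZ(\cdot-a_j)\in\cC_c^\infty(\frac34\BB)$ satisfies
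\begin{equation}\label{zeta}
\begin{aligned}
dd^c(|y|^2+\zeta)&\ge\tfrac12\,dd^c|y|^2&&\text{on }\C^d,\\
dd^c(|y|^2+\zeta)&\ge h\,dd^c|S_j^{-1}y|^2&&\text{on }S_j(\BB).
\end{aligned}
\end{equation}
Define
\[
v_l=|z'|^2+\sum_{|I|<l}h^{|I|}\,\zeta\circ S_I^{-1},\qquad v=\lim_{l\to\infty}v_l.
\]
Terms with the same $|I|$ have disjoint supports. With $\delta=h^{1/\gamma}$, (\ref{P}) therefore gives $|\nabla^i(v_{l+1}-v_l)|\le C(h)\delta^{l(\gamma-i)}$ for $i=0,1,2$. Since $\sum_l\min\{\delta^{l\beta},|y|\delta^{l(\beta-1)}\}\le C(h)|y|^\beta$, we conclude that $v\in\cC^{1,\beta}_{\rm loc}(\C^d)$.

If $|I|=k$, then $v_{k+1}\circ S_I=v_k\circ S_I+h^k\zeta$ on $\BB$. The later terms vanish near $S_I(G)$, where $G=\BB\setminus\bigcup_jS_j(\BB)$. By (\ref{zeta}) and induction on $k$,
\begin{equation}\label{vlower}
\begin{aligned}
dd^c(v_k\circ S_I)&\ge h^k\,dd^c|y|^2&&\text{on }\BB,\\
dd^c(v_l\circ S_I)&\ge\tfrac12h^k\,dd^c|y|^2&&\text{on }G,\text{ for all }l>k.
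\end{aligned}
\end{equation}

Let $u\in PSH(B_2)\cap\cC(\bar B_2)$ solve
\[
\det(u_{i\bar j})=1\quad\text{in }B_2\subset\C^n,\qquad u=\Lambda v(z')\quad\text{on }\partial B_2,
\]
where $\Lambda$ is a large constant. By (\ref{second}), $u\in\cC^{1,\beta}(\bar B_{3/2})$. The maximum principle on the discs $\{z'=\text{const}\}$ gives $u\le\Lambda v$.

\smallskip
\emph{Step 3: subsolutions.} Take $\chi\in\cC_c^\infty(\BB)$ with $0\le\chi\le1$ and $\chi=1$ on $\frac34\BB$. Put
\[
\nu_l=\sum_{|I|<l}\chi\circ S_I^{-1},\qquad\underline u_l=\Lambda v_l(z')+h^{\nu_l(z')}(|z_n|^2-4).
\]
Every $z'$ lies in some $S_I(G)$ with $|I|<l$, or in some $S_I(\BB)$ with $|I|=l$, or outside $\BB$. In the last case let $I$ be the empty word. Put $k=|I|$, and use the coordinates $(y,z_n)$ with $z'=S_Iy$. Near the point considered, $\nu_l=k+\chi_*(y)$, where $\chi_*=\chi$ in the first case and $\chi_*=0$ in the other two. For $|z_n|\le2$, the complex Hessian of $h^{\chi_*(y)}(|z_n|^2-4)$ has entries bounded by $C(h)$, and its last diagonal entry is at least $h$. So (\ref{vlower}) gives, for $\Lambda$ large depending only on $h$ and $\chi$,
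\[
dd^c\underline u_l\ge h^k\Big(\frac\Lambda4\,dd^c|y|^2+\frac h2\,dd^c|z_n|^2\Big).
\]
Thus $\underline u_l$ is plurisubharmonic in $B_2$. By (\ref{P}), its determinant in the original coordinates is at least
\[
h^{kn}\,|\det\nolimits_\C P|^{-2k}\,(\Lambda/4)^d\,h/2=(\Lambda/4)^d\,h/2,
\]
which is at least $1$ for large $\Lambda$. By comparison, $u\ge\underline u_l-\Lambda\sup|v_l-v|$. Since $\nu_l\ge|I|$ on $S_I(\bar\BB)$ for $l\ge|I|$, letting $l\to\infty$ gives
\begin{equation}\label{pinch}
0\le\Lambda v(z')-u(z)\le4h^{|I|}\qquad\text{for }z\in B_2,\ z'\in S_I(\bar\BB).
\end{equation}

\emph{Step 4: the singularities.} By (\ref{pinch}), $u$ is constant on the disc $\{z'\}\times\{|z_n|<1\}$ for each $z'\in X$. If $u$ were $\cC^2$ near a point of this disc, then $u_{n\bar n}$, and hence $\det(u_{i\bar j})$, would vanish at that point. So $\Sigma\supset X\times\{|z_n|<1\}$, and by (\ref{fixh}) this subset of $B_{3/2}$ has dimension greater than $2n-1-\beta-\eps$.

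Finally, fix $0\le\psi\in\cC_c^\infty(\{3/4<|y|<1\})$ with $\int\psi=1$. By (\ref{vlower}) and (\ref{pinch}), for $|I|=k$ and $|z_n|<1$,
\[
\int u(S_Iy,z_n)\,\psi_{1\bar1}(y)\,dV(y)\ge\Big(\frac\Lambda2-4\|\psi_{1\bar1}\|_{L^1}\Big)h^k\ge h^k,
\]
provided that $\Lambda$ was chosen large enough. We know from Theorem \ref{thm2} that $u\in W^{2,p}_{\rm loc}$, and $\partial_{y_1}\partial_{\bar y_1}=h^{k(1+1/p)}\partial_{z_1}\partial_{\bar z_1}$. So the mean of $|u_{1\bar1}|$ over $S_I(\BB)\times\{|z_n|<1\}$ is at least $ch^{-k/p}$, with $c>0$ independent of $I$. There are $J^k$ such sets with $|I|=k$. They are disjoint, and each has volume $c(n)h^{kn}$. By Jensen's inequality,
\[
\int_{\BB\times\{|z_n|<1\}}|u_{1\bar1}|^{p+\eps}\,dV\ge c\,\big(Jh^{n-(p+\eps)/p}\big)^k
\]
for every $k$. By (\ref{fixh}) the integral is infinite. As $\BB\times\{|z_n|<1\}\Subset B_{3/2}$, the restriction of $u$ to $B_{3/2}$ has all the required properties.
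\end{proof}

We close with two remarks. First, the key lemma also explains why $\Sigma$ disappears above the threshold. Under (\ref{data}), a radial mollification $u_\delta$ satisfies $0\le u_\delta-u\le K\delta^\gamma$ and $|\nabla^2u_\delta|\le C\delta^{\beta-1}$. As observed in \cite{DHH}, Proposition \ref{BT}(1) then bounds the eigenvalues of its complex Hessian from below by $\mu=c\delta^{(n-1)(1-\beta)}$. So Lemma \ref{klm}(1) applies to $w=u_\delta-K\delta^\gamma+\mu(1-|z|^2)$. If $\beta>1-2/n$, then $w-u\ge\mu/2$ on $B_{1/2}$ for small $\delta$. This recovers the full range of Theorem \ref{thm1}, of which we used only the case $\beta>\beta_0$.

Second, Theorem \ref{thm2} applies to the real equation. Let $\varphi\in\cC^{1,\beta}$ be a convex Alexandrov solution of $\det D^2\varphi=f$ on a domain in $\mathbb R^n$, with $0<f\in\cC^\alpha$. Then $u(z)=\varphi(\re z)$ solves (\ref{CMA}) with right hand side $4^{-n}f$. By (\ref{mainest}), $\varphi\in W^{2,p}_{\rm loc}$, and $\varphi$ is $\cC^{2,\alpha}$ outside a closed set of zero $(n-1-\beta)$-dimensional Hausdorff measure. Our examples need not be convex, and we make no claim of optimality in the real case.

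\section{Appendix}

Here we prove Proposition \ref{stab}. The function $x-1-\log x$ is used in a similar way, for a pair of matrices, in \cite[Lemma 2.1]{JLZ}. The additional point is to control the form $b$, which is not assumed to be small.

\begin{proof}[Proof of Proposition \ref{stab}]
By Proposition \ref{BT}(1), the mollifications of $u$ satisfy the same lower bound near the closed ball. The corresponding quantities $H_b,m,\tilde m$ converge to those of $u$. It therefore suffices to treat smooth $u$, provided that we prove a uniform positive lower bound for $\det H_b$ and use only the weaker hypothesis $\tr_gH_b\le n+2\eps^2$.

Put $\delta=e^{t_0}$ and $l(z)=t_0+\delta^{-1}b(z-z_0)$. Since $\rho$ is radial,
\[
\Phi(z,\re l(z))=\int u(z+e^{l(z)}\xi)\rho(\xi)\,dV(\xi).
\]
The map $z\mapsto z+e^{l(z)}\xi$ is holomorphic. Its differential at $z_0$ is $R_\xi X=X+b(X)\xi$, with determinant $1+b(\xi)$. Hence $H_b=\int H^\xi\rho\,dV$, where $H^\xi\ge0$ is the pullback of $(u_{i\bar j}(z_0+\delta\xi))$ by $R_\xi$, and
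\begin{equation}\label{detxi}
\det H^\xi\ge(1-\eps^2)^n\,|1+b(\xi)|^2\det g.
\end{equation}

For $\zeta\in\C$, the mean of $|1+e^{i\theta}\zeta|^{2/n}$ over $\theta$ is at least $1+n^{-2}\min\{1,|\zeta|^2\}$. For $|\zeta|<1$ this follows from Parseval's identity for $(1+\zeta)^{1/n}$. For $|\zeta|\ge1$ it follows from the monotonicity of circular means of subharmonic functions. By (\ref{detxi}) and the concavity of $\det^{1/n}$,
\[
\frac1n\tr_gH_b\ge\Big(\frac{\det H_b}{\det g}\Big)^{1/n}\ge(1-\eps^2)\big(1+c(n)\min\{1,|b|^2\}\big).
\]
This is the required lower bound for $\det H_b$.

Assume now that $\tr_gH_b\le n+2\eps^2$. From here on $C$ depends only on $n$. If $\eps_n$ is small, the last inequality forces $|b|\le C\eps\le1/2$. Then $\int\log|1+b(\xi)|\,\rho\,dV=0$ by the mean value property. Let $x_1(\xi),\dots,x_n(\xi)>0$ be the eigenvalues of $H^\xi$ with respect to $g$, and put $\Psi(x)=x-1-\log x\ge0$. By (\ref{detxi}),
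\[
\int\sum_i\Psi(x_i)\,\rho\,dV\le\tr_gH_b-n-n\log(1-\eps^2)\le C\eps^2.
\]
Since $|x-1|\le C(\Psi(x)+\Psi(x)^{1/2})$ for all $x>0$, it follows that $\int\max_i|x_i-1|\,\rho\,dV\le C\eps$. Furthermore,
\[
|\tr H^\xi-\tr g|\le\max_i|x_i-1|\tr g,\qquad|\Delta u(z_0+\delta\xi)-\tr H^\xi|\le C\eps\tr H^\xi,
\]
the second inequality because $\|R_\xi-I\|\le C\eps$ for $|\xi|\le1$. Therefore
\[
\int|\Delta u(z_0+\delta\xi)-\tr g|\,\rho(\xi)\,dV(\xi)\le C\eps\tr g.
\]
As $\tilde\rho\le C\rho$, this gives the estimate for both $m$ and $\tilde m$.
\end{proof}

\end{document}
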